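# Resilient Hamiltonicity of random and pseudorandom digraphs, down to constant degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hefetz, Steger and Sudakov extended Ghouila-Houri's theorem to the random digraph $\mathcal D(n,p)$ with $p\gg\log n/\sqrt n$, and Montgomery extended it to the Hamiltonicity threshold. We prove a deterministic theorem that holds already at constant degree. For $p\ge C/n$, it shows that asymptotically almost surely every subdigraph of $\mathcal D(n,p)$ with minimum semidegree at least $(1/2+\varepsilon)pn$ is Hamiltonian. It gives the same resilience for every $d$-regular digraph with second singular value at most $d/C$. In particular, the directed analogue of the Krivelevich–Sudakov conjecture holds. The constant $C$ is polynomial in $1/\varepsilon$, which improves a tower-type bound even for undirected graphs.

## 1. Introduction

Digraphs have no parallel arcs, but may contain both $xy$ and $yx$. A loop counts as a cycle of length one. For vertex sets $X,Y$, not necessarily disjoint, $e(X,Y)$ is the number of arcs $xy$ with $x\in X$ and $y\in Y$. The minimum of all in- and out-degrees is denoted $\delta^0$.

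An *$(n,d,\lambda)$-digraph* is a loopless digraph on $n$ vertices, with all in- and out-degrees equal to $d\ge1$, whose adjacency matrix $A$ satisfies $\|A-\frac dnJ\|\le\lambda$. Here $J$ is the all-ones matrix and $\|\cdot\|$ is the operator norm. Symmetric $A$ gives the usual $(n,d,\lambda)$-graphs.

### Previous results

Hefetz, Steger and Sudakov [11] proved that, for $p\gg\log n/\sqrt n$, asymptotically almost surely (a.a.s.) every spanning subdigraph of $\mathcal D(n,p)$ with $\delta^0\ge(1/2+\varepsilon)pn$ is Hamiltonian. Ferber, Nenadov, Noever, Peter and Škorić [9] extended this to $p\gg\log^8n/n$. Montgomery [18] proved a hitting-time version, which covers $p\ge(\log n+\omega(1))/n$.

The pseudorandomness criteria for directed Hamiltonicity in [8, 18] require degrees at least of order $\log n$. The robust expansion criterion of Kühn, Osthus and Treglown [15] requires linear degrees, and its extension by Lo and Patel [17] requires polynomial degrees.

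More is known for undirected graphs.

- Condon, Espuny Díaz, Girão, Kühn and Osthus [3] proved Dirac's theorem for random regular graphs of large constant degree.
- Draganić, Montgomery, Munhá Correia, Pokrovskiy and Sudakov [6] proved the Krivelevich–Sudakov conjecture: $(n,d,\lambda)$-graphs with $d/\lambda\ge C$ are Hamiltonian.
- Draganić, Kim, Lee, Munhá Correia, Pavez-Signé and Sudakov [5] extended this to spanning subgraphs of minimum degree $(1/2+\varepsilon)d$. Their $C$ is of tower type in $1/\varepsilon$. They show that $C=\Omega(1/\varepsilon)$ is necessary and ask for the optimal dependence.
- At polylogarithmic degree a much weaker spectral gap suffices for Hamiltonicity, by Bradač and Janzer [1] and Müyesser [19].

The proofs in [3, 5, 6] use Pósa rotations. These reverse subpaths, so they are unavailable in digraphs.

### New results

Call an $n$-vertex digraph *$(p,\eta)$-sparse* if
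$$e(X,Y)\le p|X||Y|+\eta pn(|X|+|Y|)\qquad\text{for all }X,Y.$$

**Theorem 1.** There is an absolute constant $K$ with the following property. Let $0<\nu\le1/2$, $p>0$ and $n\ge\nu^{-K}$. A $(p,\nu^K)$-sparse digraph on $n$ vertices has a directed Hamilton cycle if
$$e(X,Y)\ge\nu pn\min(|X|,|Y|)\qquad\text{whenever }|X|+|Y|=n.\tag{1}$$

**Theorem 2.** There is an absolute constant $K'$ such that the following hold for $0<\varepsilon\le1/2$ and $C=\varepsilon^{-K'}$.

(a) Every $(p,1/C)$-sparse digraph with $p>0$, $n\ge C$ vertices and $\delta^0\ge(1/2+\varepsilon)pn$ is Hamiltonian.

(b) If $C/n\le p\le1$, then a.a.s. every subdigraph $H$ of $\mathcal D(n,p)$, spanning or not, with $\delta^0(H)\ge(1/2+\varepsilon)pn$ has a directed cycle through all of $V(H)$.

(c) If $d/\lambda\ge C$, then every spanning subdigraph of an $(n,d,\lambda)$-digraph with $\delta^0\ge(1/2+\varepsilon)d$ is Hamiltonian.

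(d) If $d/\lambda\ge C$, then every orientation of a spanning subgraph of an $(n,d,\lambda)$-graph with $\delta^0\ge(3/8+\varepsilon)d$ is Hamiltonian.

Part (b) extends the theorem of [11] to constant average degree, below the range of [18]. We do not address the hitting-time statement of [18].

Part (c) removes randomness altogether. It applies, for example, to random $d$-regular digraphs for every fixed $d\ge\varepsilon^{-O(1)}$. Indeed, these a.a.s. have $\lambda=O(\sqrt d)$, by [2] after conditioning on the absence of loops. For symmetric digraphs, (c) replaces the tower-type bound of [5] by a polynomial one.

Part (d) is a sparse version of a theorem of Kelly, Kühn and Osthus [13]. The constants $1/2$ and $3/8$ cannot be lowered, even when the host is complete [10, 11].

### Method

As in work on random digraphs [4], we start from a cycle factor (a spanning union of disjoint cycles) and remove unwanted cycles. The main new ingredient is Lemma 5, which does this in a deterministic digraph of bounded degree. We delete an arc of an unwanted cycle and try to repair the factor along an augmenting path. If the loose ends are badly placed, we split them into several loose ends. An energy built from a truncated Green's function shows that this process terminates.

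The last cycles are merged using a version of the sorting-network method [6, 12]. We use its "Hamilton router" form, due to Bowtell, Montgomery, Müyesser and Pokrovskiy (see [19, §4]).

Besides Hall's theorem, the local lemma and standard concentration inequalities, we need one external result.

**Theorem (Kyng, Luh and Song [16]).** Let $\xi_i$ be finitely many independent real random variables with finite supports, and let $u_i\in\mathbb R^m$. Put $\sigma^2=\|\sum_i\operatorname{Var}(\xi_i)(u_iu_i^{\mathsf T})^2\|$. Then some outcome satisfies $\|\sum_i(\xi_i-\mathbb E\xi_i)u_iu_i^{\mathsf T}\|\le4\sigma$.

From now on, $a\ll b$ means $0<a\le(b/2)^L$ for a sufficiently large absolute constant $L$. All dependences are therefore polynomial.

## 2. Networks

An $n$-vertex digraph with adjacency matrix $A$ is *$d$-thin* if:

- **(T1)** all in- and out-degrees are at most $d$;
- **(T2)** $e(X,Y)\le\frac dn|X||Y|+4\sqrt d\,(|X|+|Y|)$ for all $X,Y$;
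- **(T3)** the submatrix $A[X,Y]$ has norm at most $7\sqrt d$ whenever $|X|,|Y|\le n/d^2$.

It is a *$(\nu,d)$-network* if also:

- **(N)** $e(X,Y)\ge\nu d\min(|X|,|Y|)$ whenever $|X|+|Y|=n$.

These properties are invariant under transposing $A$, and under permuting its rows and columns independently. Properties (T1)–(T3) pass to square submatrices. Property (N) implies $\delta^0\ge\nu d$.

**Lemma 3.** Let $D$ be a $d$-thin digraph on a set $V$ of $n$ vertices, and let $X,N\subseteq V$. The following hold, also with all arcs reversed.

(a) If $1/d\ll c$ and $e(X,N)\ge cd|X|$, then $|N|\ge\min(cn/2,\ d^{1/3}|X|)$.

(b) Suppose $D$ is a $(\nu,d)$-network and $0<\beta<1$. If $|X|\le(1-\beta)n$ and $e(X,V\setminus N)\le\beta\nu d|X|/2$, then $|N|\ge(1+\beta\nu/2)|X|$.

*Proof.* We may assume $X\neq\emptyset$. If (a) failed, (T2) would give $cd\le cd/2+4\sqrt d(1+d^{1/3})$, which is false.

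For (b), choose $Y$ with $|Y|=n-|X|$ and $|Y\cap N|=\max(0,|N|-|X|)$. Then
$$\beta\nu d|X|\le e(X,Y)\le\beta\nu d|X|/2+d|Y\cap N|.\qquad\square$$

By (b) and Hall's theorem, every network has a cycle factor.

The next lemma is due to Feldman, Friedman and Pippenger [7]. Consider a finite set of *requests*, where each request $r$ has a finite list $\Lambda(r)$. Write $\Lambda(S)=\bigcup_{r\in S}\Lambda(r)$. An *assignment* is an injection $f$, defined on some set $R$ of requests, with $f(r)\in\Lambda(r)$.

**Lemma 4.** Suppose $|\Lambda(S)|\ge2|S|$ whenever $|S|\le2s$. Then there is a family of *good* assignments that contains the empty assignment and is closed under restriction. Moreover, every good assignment on fewer than $s$ requests has a good extension to any one further request.

*Proof.* Call $f$ good if
$$\sigma(S):=|\Lambda(S)\setminus f(R)|-|S\setminus R|\ge0\qquad\text{whenever }|S|\le2s.$$
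The empty assignment is good, and restriction does not decrease $\sigma$.

Let $f$ be good with $|R|<s$, and let $r\notin R$. Call $S$ tight if $|S|\le2s$ and $\sigma(S)=0$. Since $\sigma(S)\ge|S|-|R|$, tight sets have size less than $s$. As $\sigma$ is submodular, a union of two tight sets is tight. Hence the union $S^*$ of all tight sets avoiding $r$ is tight.

Since $\sigma(S^*\cup\{r\})\ge0$, there is $y\in\Lambda(r)\setminus(f(R)\cup\Lambda(S^*))$. Set $f(r)=y$. This leaves $\sigma$ unchanged on sets containing $r$ and on tight sets avoiding $r$. It lowers every other value by at most one. $\square$

## 3. Removing a cycle

Let $F$ be a cycle factor of a digraph on a set $V$ of $n$ vertices. Suppose some subsets of $V$ are declared *settled*, and that every superset of a settled set is settled. A path or cycle is settled if its vertex set is.

Suppose also that $V$ is partitioned into *blocks* of at most $n^{0.8}$ vertices, each block being a subpath of $F$ or a whole cycle of $F$. An arc of $F$ is *safe* if it belongs to a cycle block, or if it belongs to a path block and its deletion splits that block into two settled paths.

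**Lemma 5.** Let $1/n\ll1/d\ll\delta\ll\nu$, and let $F$ be a cycle factor, as above, of a $(\nu,d)$-network $D$. Suppose that at most $\delta n$ arcs of $F$ are unsafe and that $F$ has an unsettled cycle. Then $D$ has a cycle factor $F'$ with fewer unsettled cycles than $F$ and with $|F\setminus F'|\le n^{0.1}$.

*Proof.* Choose $\rho$ and $\gamma$ with
$$1/n\ll1/d\ll1/\rho\ll\delta\ll\gamma\ll\nu.$$
Write $u^-$ and $u^+$ for the predecessor and successor of $u$ in $F$. Fix an arc $e_0$ of an unsettled cycle.

### Step 1. Weight vectors

Let $\Pi$ be the permutation matrix of $F$, and put
$$Q=\tfrac1d(A+A^{\mathsf T})(\Pi^{-1}+\mathrm{Id}+\Pi).$$
Thus $Q$ moves from $x$ to a neighbour $u$, and then to $u^-$, $u$ or $u^+$. Its row and column sums are at most $6$.

Given a vector $f\ge0$, let $Y=\{y:f(y)>d^3\|f\|_1/n\}$. Then $|Y|\le n/d^3$, so $Y$ has at most $n/d^2$ in-neighbours. Apply (T3) to $f1_Y$, and $\|A\|\le d$ to the rest of $f$. This gives
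$$\|Af\|_2\le7\sqrt d\,\|f\|_2+d^{5/2}\|f\|_1/\sqrt n.$$
The same holds for $A^{\mathsf T}$. With $\theta=42/\sqrt d$, induction on $t$ now gives
$$\|Q^tf\|_2\le\theta^t\|f\|_2+6^td^2\|f\|_1/\sqrt n,\tag{2}$$
and likewise for $Q^{\mathsf T}$.

Let $a$ be the least integer with $\theta^a\le n^{-1/2}$. The hierarchy gives $(6\rho)^{2a}\le n^{0.001}$. By (2) and Cauchy–Schwarz, every entry of $(\rho Q)^{2a}$ is at most
$$\rho^{2a}(2\cdot6^ad^2)^2/n\le n^{-0.99}.$$

Let $\mathcal B$ be the set of blocks, and let $c_y\in\mathbb R^{\mathcal B}$ be the unit coordinate vector of the block containing $y$. Define
$$\mu_x=\sum_{t=1}^{2a-1}\rho^t\sum_yQ^t(x,y)\,c_y,\qquad w_x=c_x+\mu_x.$$
These vectors are nonnegative, and $\|w_x\|_1\le n^{0.001}$. We have
$$\rho\sum_yQ(x,y)w_y=\mu_x+\sum_y(\rho Q)^{2a}(x,y)\,c_y.$$
Every coordinate of the last sum is at most $n^{-0.99}n^{0.8}=n^{-0.19}$. So, for either sign and every $z\ge0$ with $\|z\|_1\le n^{0.09}$,
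$$\sum_{u\in N^\pm(x)}\langle w_{u^-}+w_u+w_{u^+},\,z\rangle\le\frac d\rho\big(\langle\mu_x,z\rangle+n^{-0.1}\big).\tag{3}$$

For each block $b$, (2) also gives
$$\Big\|\sum_{t=1}^{2a-1}\rho^tQ^t1_b\Big\|_2\le\big(2\rho\theta+d^2n^{0.001}n^{-0.1}\big)\sqrt{|b|}\le\sqrt{\delta|b|}.$$
Squaring and summing over $b$ yields $\sum_x\|\mu_x\|_2^2\le\delta n$. Hence $\|\mu_x\|_2\le1$ for all but at most $\delta n$ vertices.

### Step 2. Colours and heights

Colour each block red independently with probability $r=\nu^2/12$. Suppose $\|\mu_x\|_2\le1$, and let $n_b$ be the number of out-neighbours of $x$ in block $b$. Then $\mu_x(b)\ge\rho n_b/d$, so $\sum_bn_b^2\le d^2/\rho^2$. The same holds for in-neighbours. By Chebyshev's inequality, with probability at least $1-\delta$,
$$x\text{ has at most }2rd\text{ red out-neighbours and at least }r\nu d/2\text{ red in-neighbours.}\tag{4}$$
Fix a colouring for which (4) fails for at most $\delta n$ such vertices $x$.

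Let $Z$ consist of the vertices with $\|\mu_x\|_2>1$, the vertices failing (4), and the ends of unsafe arcs. Then $|Z|\le4\delta n$.

Write $Q(X,Y)=\sum_{x\in X,\,y\in Y}Q(x,y)$. By (T2),
$$Q(X,Y)\le60\delta s\qquad\text{if }|X|,|Y|\le s\le9\delta n.\tag{5}$$
Starting from $Z$, repeatedly add to the current set $Z'$ a vertex $x\notin Z'$ with $Q(x,Z')>\gamma^2$. After $\lceil4\delta n\rceil$ additions we would have $|Z'|\le9\delta n$ and $Q(Z',Z')>4\gamma^2\delta n$, contradicting (5). So the process stops at a set $Z_0$ with $|Z_0|\le9\delta n$.

Put $Z_{j+1}=\{x:Q(x,Z_j)>\gamma^2\}$. Then $Z_0\supseteq Z_1\supseteq\cdots$, and (5) gives
$$|Z_{j+1}|\le60\delta\gamma^{-2}|Z_j|\le4^{-2000}|Z_j|.$$
The *height* $h(x)$ is the least $j\ge0$ with $x\notin Z_j$. Thus $4^{h(x)}\le n^{0.001}$, and vertices of height zero lie outside $Z$.

A neighbour $u$ of $x$ is *descending* if $u^-,u,u^+$ all have height at most $\max(h(x)-1,0)$. By construction, every vertex has at most $\gamma^2d$ neighbours that are not descending.

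### Step 3. Reserved vertices

We claim that there is a set $I\subseteq V$ such that:

- $I$ avoids the ends of $e_0$, and no arc of $F$ joins two distinct vertices of $I$;
- every in- or out-neighbourhood contains at least $2\gamma^2d$ vertices of $I$;
- every in- or out-neighbourhood contains at most $4\gamma d$ vertices $u$ with $\{u^-,u,u^+\}\cap I\ne\emptyset$.

Put each vertex into a set $I_0$ independently with probability $\gamma$. Let $I$ consist of the $u\in I_0$, other than the ends of $e_0$, with $u^+\notin I_0\setminus\{u\}$. The first property holds.

For a given neighbourhood, the expected number of vertices in $I$ is at least $3\gamma^2d$. The expected number of vertices $u$ with $\{u^-,u,u^+\}\cap I_0\neq\emptyset$ is at most $3\gamma d$. These two counts are determined by at most $3d$ of the random choices, and each choice changes them by at most $3$. By the bounded differences inequality, the neighbourhood fails with probability at most $2e^{-\gamma^4d/14}$. Each failure event depends on at most $18d^2$ others, so the local lemma proves the claim.

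Call $u$ *free* if $u^-,u,u^+$ all have height zero and lie outside $I$. A vertex of height zero has at most $5\gamma d$ non-free neighbours in each direction.

A *stub* is a pair $s=(x,\pm)$. It inherits the height of $x$, and we write $\mu_s=\mu_x$. Let $\Lambda(s)$ be the set of descending vertices in $N^\pm(x)\cap I$, so that $|\Lambda(s)|\ge\gamma^2d$.

Let $S$ be a set of at most $n/d^3$ stubs. At least half of them have the same sign. Let $X$ be the set of their vertices, and let $Y$ be the union of their lists. By (T3), $\gamma^2d|X|\le7\sqrt{d|X||Y|}$. Hence $|\Lambda(S)|\ge2k|S|$, where $k=\lfloor\gamma^4d/200\rfloor$. Lemma 4, applied with $k$ copies of each stub, gives the following.

> If at most $n^{0.1}$ distinct stubs are presented one at a time, each can be given $k$ *candidates* from its list on arrival, with no vertex given out twice.

### Step 4. Splitting

We maintain a set $M$ of arcs with all in- and out-degrees at most one. Initially $M=F-e_0$. The *stubs of $M$* are the $(x,+)$ for which $x$ has no out-arc in $M$, and the $(x,-)$ for which $x$ has no in-arc in $M$. The two signs occur equally often.

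We will remove all stubs without increasing the number of unsettled cycles of $M$. The final $M$ will be $F'$. Only original arcs of $F$ will be deleted, so a stub that has been removed never reappears.

A block is *touched* if it contains an end of a deleted arc. Untouched blocks are contained in $M$ and carry no stubs.

To *split* a stub $(x,+)$, obtain its candidates, choose one candidate $u$, delete the arcs of $F$ at $u$, and add $xu$. The stub is replaced by
$$(u^-,+),\qquad(u,+),\qquad(u^+,-),$$
or just by $(u,+)$ if $F$ has a loop at $u$. No cycle is created, because $u$ now has no out-arc. A stub $(x,-)$ is split symmetrically, by adding $ux$.

The only other move we use deletes no arc meeting $I$. By the first property of $I$, and since no candidate is given out twice, the arcs of $F$ at $u$ are still present when $u$ is chosen. So splitting is well defined.

First, while some stub has positive height, split it using any candidate. The sum $\sum_s4^{h(s)}$ over the stubs of $M$ starts at most $2n^{0.001}$, and each such split lowers it by at least one. So after at most $2n^{0.001}$ splits, all stubs have height zero. They will have height zero from now on.

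### Step 5. The energy

Let $S$ be the current set of stubs, and let $\tau\in\{0,1\}^{\mathcal B}$ indicate the touched blocks. Define
$$\Psi=|S|+\sum_{s\in S}\langle\mu_s,\tau\rangle+\sum_{\{s,s'\}\in\binom S2}\langle\mu_s,\mu_{s'}\rangle.$$
Since $\|\mu_s\|_2\le1$, at this point $\Psi\le n^{0.01}$.

We show that whenever $S\ne\emptyset$, there is a move that lowers $\Psi$ by at least one, deletes at most $n^{0.01}$ arcs, and does not increase the number of unsettled cycles. This proves the lemma, since there are then at most $n^{0.01}$ such moves and at most $2n^{0.02}$ deletions in total. Inductively, these bounds also keep us within the ranges allowed in (3) and in Step 3.

For $s\in S$, put
$$z_s=\tau+\sum_{s'\in S\setminus\{s\}}\mu_{s'},\qquad\ell(s)=\langle\mu_s,z_s\rangle.$$

**Case 1: some stub $s$ has $\ell(s)\ge30$.** By (3), one of its $k$ candidates $u$ satisfies
$$\langle w_{u^-}+w_u+w_{u^+},\,z_s\rangle\le\frac d{k\rho}(\ell(s)+1)\le\ell(s)/2.$$
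Split $s$ using $u$. The new stubs have height zero, because $u$ is descending.

Removing $s$ lowers $\Psi$ by $1+\ell(s)$. The terms pairing a new stub or newly touched block with an old stub or previously touched block total at most $\ell(s)/2$, by the last display. The new stubs add at most $3$ to $|S|$. They add at most $9$ through the newly touched blocks, and at most $3$ through each other. So $\Psi$ changes by at most $14-\ell(s)/2\le-1$.

**Case 2: $\ell(s)<30$ for every $s\in S$.** Choose stubs $(x_0,+)$ and $(y_0,-)$. Let $z$ be $\tau$ plus the sum of $\mu_s$ over all the other stubs. Put $\kappa_i=4^{-i}+n^{-0.1}$.

A *forward sequence* is a sequence $x_0,x_1,\dots,x_t$ such that, for $1\le i\le t$, the vertex $x_i^+$ is a free, non-red out-neighbour of $x_{i-1}$, and
$$\langle w_{x_i},z\rangle\le\kappa_i,\qquad\Big\langle w_{x_i},\sum_{1\le j<i}c_{x_j}\Big\rangle<1.\tag{6}$$
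A *backward sequence* is a sequence $y_0,y_1,\dots,y_t$ such that each $y_i^-$ with $i\ge1$ is a free, red in-neighbour of $y_{i-1}$, and (6) holds with $y$ in place of $x$. All terms of these sequences have height zero.

Consider a forward sequence with $t\le n^{0.01}$. We count the $u\in N^+(x_t)$ for which $x_{t+1}=u^-$ would violate (6).

We have $\langle\mu_{x_0},z\rangle<30$, and $\langle\mu_{x_t},z\rangle\le\kappa_t$ if $t\ge1$. By (3) and Markov's inequality, at most $124d/\rho$ choices violate the first condition. Also,
$$\Big\langle\mu_{x_t},\sum_{1\le j\le t}c_{x_j}\Big\rangle\le2,$$
by (6) and $\|\mu_{x_t}\|_2\le1$. So at most $3d/\rho$ choices violate the second condition. The same counts hold for backward sequences. Since $127/\rho\le\gamma$, (4) and Step 3 give:

- all but at most $(2r+6\gamma)d\le\nu^2d/4$ out-neighbours of $x_t$ extend a forward sequence;
- at least $(r\nu/2-6\gamma)d\ge\gamma d$ in-neighbours of $y_t$ extend a backward sequence.

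Let $X_t$ and $Y_t$ be the sets of last terms of forward and backward sequences with $t$ steps. Lemma 3(b), with $\beta=\nu/2$, gives $|X_{t+1}|\ge(1+\nu^2/4)|X_t|$ as long as $|X_t|\le(1-\nu/2)n$. Lemma 3(a) gives $|Y_{t+1}|\ge\min(\gamma n/2,\,2|Y_t|)$. Hence there are $1\le t,t'\le n^{0.01}/2$ with
$$|X_t|>(1-\nu/2)n,\qquad|Y_{t'}|\ge\gamma n/2.$$
By Lemma 3(a), $Y_{t'}$ has at least $\nu n/2$ in-neighbours, so one of them lies in $X_t$. Fix a forward and a backward sequence for which $x_ty_{t'}$ is an arc.

For $1\le i\le t$ and $1\le j\le t'$, delete the arcs $x_ix_i^+$ and $y_j^-y_j$. Then add the arcs
$$x_{i-1}x_i^+,\qquad y_j^-y_{j-1},\qquad x_ty_{t'}.$$
By freeness, the deleted arcs avoid $I$ and are safe. Their blocks were untouched, by the first condition in (6). These blocks are distinct, by the second condition and the colours. So the move is valid. It removes the two chosen stubs and creates none.

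The newly touched blocks raise $\Psi$ by at most
$$\sum_{i=1}^t\kappa_i+\sum_{j=1}^{t'}\kappa_j\le2/3+n^{-0.09}<1.$$
Removing two stubs lowers $\Psi$ by at least $2$, so $\Psi$ falls by at least one.

Finally, consider a cycle created by this move. It contains an added arc, and hence an end $v$ of one of the arcs just deleted. That arc is the only one ever deleted from its block $b$. So the cycle contains the whole remaining piece of $b$ through $v$.

If $b$ is a path block, this piece is settled, and so is the new cycle. If $b$ is a cycle block, the new cycle contains every vertex of $b$. Thus each new unsettled cycle contains the vertex set of an unsettled cycle destroyed by the move. The new cycles are disjoint, so the number of unsettled cycles does not increase. $\square$

**Corollary 6.** Let $1/n\ll1/d\ll\delta\ll\nu$, and let $D$ be a $(\nu,d)$-network on $n$ vertices.

(a) $D$ has a cycle factor with at most $n^{0.3}$ cycles.

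(b) Let $H\subseteq V(D)$. Suppose $D$ has a cycle factor in which at most $2n^{0.3}$ cycles avoid $H$, and at most $\delta n/2$ vertices lie on cycles longer than $\sqrt n$. Then $D$ has a cycle factor in which every cycle meets $H$.

*Proof.* (a) Call a set settled if it has at least $n^{0.7}$ vertices. Take a cycle factor with the fewest unsettled cycles. Make each cycle of length at most $n^{0.8}$ a block. Cut the other cycles into path blocks with between $n^{0.8}/3$ and $n^{0.8}$ vertices. At most $9n^{0.9}\le\delta n$ arcs are unsafe. By Lemma 5 and minimality, every cycle is settled.

(b) Call a set settled if it meets $H$, and apply Lemma 5 repeatedly. Each time, take as blocks the cycles of length at most $\sqrt n$ and the remaining single vertices. At most $2n^{0.3}$ applications are needed, and each destroys at most $n^{0.1}$ of the original short cycles. So there are always at most $\delta n/2+2n^{0.9}\le\delta n$ unsafe arcs. $\square$

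## 4. Reduction to networks

In this section and the next, fix
$$1/n,\ \eta\ \ll\ 1/d\ \ll\ \nu_1\ \ll\ q\ \ll\ \nu_0\ \ll\ \nu.$$
Let $D_0$ be a $(p,\eta)$-sparse digraph on a set $V$ of $n$ vertices that satisfies (1). To prove Theorem 1, it suffices to show that $D_0$ is Hamiltonian.

**Lemma 7.** $D_0$ has a $d$-thin spanning subdigraph $D$ with $\delta^0(D)\ge\nu d/5$ and
$$e_D(X,Y)\ge\tfrac{\nu d}4\min(|X|,|Y|)-7\sqrt d\,n\qquad\text{whenever }|X|+|Y|=n.\tag{7}$$

*Proof.* Put $\Delta=pn$. By (1), $\delta^0(D_0)\ge\nu\Delta$. Sparseness applied to a single arc gives $1\le\Delta/n+2\eta\Delta$, so $\Delta\ge d$.

We use a standard degeneracy observation. Suppose $e(X',Y')\le b(|X'|+|Y'|)$ for all $X'\subseteq X$ and $Y'\subseteq Y$. Then each arc from $X$ to $Y$ can be assigned to its tail or its head so that every vertex receives at most $2b$ arcs in each role. To see this, repeatedly remove a vertex of minimum degree from the corresponding bipartite graph.

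*Bounding the degrees.* Let $Y$ be the set of vertices of in-degree greater than $2\Delta$. Sparseness gives $2\Delta|Y|\le\Delta|Y|+2\eta\Delta n$, so $|Y|\le2\eta n$. The observation therefore applies to $(V,Y)$ with $b=3\eta\Delta$. At each $y\in Y$, delete in-arcs assigned to their tails until the in-degree is $\lfloor2\Delta\rfloor$. Every out-degree falls by at most $6\eta\Delta$.

Now do the same with directions reversed. The resulting digraph $D_1$ has all in- and out-degrees between $(\nu-6\eta)\Delta$ and $2\Delta$. At most $12\eta\Delta n$ arcs have been deleted. Let $A_1$ be its adjacency matrix.

*Sparsifying.* For each arc $xy$ of $D_1$, take the vector $u_{xy}=(1_x,1_y)\in\mathbb R^{2n}$ and a Bernoulli variable of mean $\zeta=d/(4\Delta)$. The matrix $\sum u_{xy}u_{xy}^{\mathsf T}$ has the degrees of $D_1$ on its diagonal and has $A_1$ as an off-diagonal block. Its norm is at most $4\Delta$.

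Since $(u_{xy}u_{xy}^{\mathsf T})^2=2u_{xy}u_{xy}^{\mathsf T}$, the Kyng–Luh–Song theorem applies with $\sigma^2\le2d$. It gives a spanning subdigraph $D$ whose adjacency matrix satisfies
$$\|A-\zeta A_1\|\le6\sqrt d.$$
Moreover, each degree in $D$ is within $6\sqrt d$ of $\zeta$ times the corresponding degree in $D_1$. These bounds give (T1), (T2), (7) and $\delta^0(D)\ge\nu d/5$.

For (T3), let $|X|,|Y|\le n/d^2$. The observation applies to $(X,Y)$ in $D_1$ with $b=2\Delta/d^2$. So $A_1[X,Y]$ is a sum of two nonnegative matrices. One has row sums at most $4\Delta/d^2$ and column sums at most $2\Delta$, and the other has these bounds exchanged. Each has norm at most $\sqrt8\,\Delta/d$. Hence $\|A[X,Y]\|\le\sqrt2+6\sqrt d\le7\sqrt d$. $\square$

From now on we work in $D$. Put $q_0=1-3q$, $q_1=q_2=q_3=q$ and $\nu_2=\nu_3=\nu_1$.

**Lemma 8.** There is a partition $V=V_0\cup V_1\cup V_2\cup V_3$ such that the following hold for each $i$.

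- **(P1)** $q_in/2\le|V_i|\le2q_in$.
- **(P2)** Every vertex has at least $q_i\nu d/6$ in-neighbours in $V_i$, and at least as many as this bound of out-neighbours in $V_i$.
- **(P3)** Let $U$ be a union of parts. If $V_i\subseteq S,T\subseteq U$ and $|S|=|T|\ge|U|-n^{0.9}$, then $A[S,T]$ is the adjacency matrix of a $(\nu_i,d)$-network.

*Proof.* Assign the vertices independently, choosing $V_i$ with probability $q_i$. Each of the $2n$ neighbourhoods violates (P2) with probability at most $d^{-4}$, and this event depends on at most $2d^2$ others. By the general local lemma, (P2) holds with probability at least
$$(1-d^{-3})^{2n}\ge e^{-n/d}.$$
Property (P1) fails with probability at most $e^{-\nu_1n}$.

For (P3) we use a container argument in the style of Kleitman and Winston [14]. Fix $i$, and put
$$\kappa=\nu_i^{1/3},\qquad\alpha=q_i\nu/10,\qquad\beta=\alpha\nu/20.$$
Let $B$ be the bipartite graph on two copies of $V$ with biadjacency matrix $A$. We identify a pair $(X,Y)$ with a vertex set of $B$.

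Suppose a set $W\subseteq V(B)$ spans at most $\kappa^3dn$ edges. Let $E$ initially consist of the vertices of $W$ with more than $\kappa^2d$ neighbours in $W$. There are at most $2\kappa n$ of these. Let $O(E)$ be the set of vertices of $B$ with at most $\kappa^2d$ neighbours in $E$.

While some vertex of $W\setminus E$ has more than $\kappa d$ neighbours in $O(E)$, add it to $E$. Throughout, $W\setminus E\subseteq O(E)$. A vertex of $B$ is counted as such a neighbour at most $\kappa^2d+1\le2\kappa^2d$ times, so the process ends with $|E|\le6\kappa n$. At that point $W$ lies in the *container*
$$E\cup\{v\in O(E):v\text{ has at most }\kappa d\text{ neighbours in }O(E)\}.$$
This set is determined by $E$ and spans at most $7\kappa dn$ edges. There are at most $e^{\sqrt\kappa n}$ containers.

Call a container $(\tilde X,\tilde Y)$ *small* if $|\tilde X|+|\tilde Y|<(1-\beta)n$. Fix a choice of parts, including $V_i$, and let $U$ be their union. By Hoeffding's inequality and a union bound, every small container satisfies
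$$|\tilde X\cap U|+|\tilde Y\cap U|<|U|-q_i\beta n/2,\tag{8}$$
except with probability at most $\exp(\sqrt\kappa n-q_i^2\beta^2n/2)\le e^{-\nu_1n}$. There are $32$ choices of $(i,U)$, and $33e^{-\nu_1n}<e^{-n/d}$. So some partition satisfies (P1), (P2) and every instance of (8). Fix one.

Let $S,T$ be as in (P3). Only (N) needs checking. Take $X\subseteq S$ and $Y\subseteq T$ with $|X|+|Y|=|S|$. By symmetry, assume $|X|\le|Y|$.

If $|X|\le\alpha n$, we use $|T\setminus Y|=|X|$. By (P2) and (T2),
$$e(X,Y)\ge(q_i\nu d/6-\alpha d-8\sqrt d)|X|\ge\nu_id|X|.$$

If $|X|>\alpha n$, suppose that $e(X,Y)<\nu_idn$. Then $(X,Y)$ lies in a container $(\tilde X,\tilde Y)$, which is not small by (8). By deleting vertices, or adding at most $\beta n$ vertices, we can turn this container into a pair of total size $n$ with both sets of size at least $\alpha n$. So (7) gives
$$e(\tilde X,\tilde Y)\ge(5\beta-\beta-7/\sqrt d)\,dn>7\kappa dn,$$
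a contradiction. $\square$

## 5. Proof of Theorem 1

By (P3) and Corollary 6(a), $D[V_0]$ has a cycle factor with at most $n^{0.3}$ cycles. Cut it into directed paths $P_1,\dots,P_m$, each with at most $\sqrt n/2$ vertices, where $2\le m\le3\sqrt n$.

### Adding paths

We use the standard method of growing trees and discarding their unused parts (see [7, 18]).

Put $c=q\nu/6$. Take requests $(v,\pm,j)$, for $v\in V$ and $j\in\{1,2,3\}$, with lists $N^\pm(v)\cap V_1$. Any set $S$ of requests involves at least $|S|/6$ distinct vertices with a common sign. So (P2) and Lemma 3(a) give $|\Lambda(S)|\ge2|S|$ whenever $|S|\le cn/4$. Thus Lemma 4 applies with $s=\lfloor cn/8\rfloor$.

We build a subdigraph $\Gamma$ of $D$ with at most $n^{0.6}$ vertices and with all total degrees at most three. Initially $\Gamma$ has no arcs, and consists of the ends of the $P_i$ and $m-1$ vertices of $V_2$. We maintain a good assignment with image $V(\Gamma)\cap V_1$. If it assigns $u$ to a request at $v$, then the corresponding arc between $v$ and $u$ belongs to $\Gamma$.

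Choose integers $g$ and $t$ with
$$cn/100\le2^g\le cn/50,\qquad\nu_1^{-2}\le t\le\nu_1^{-2}+4,$$
such that $\ell=2g+t+1$ is divisible by four. Then $\ell\le n^{0.01}$.

**Claim.** Subject to the bounds on the order and degrees of $\Gamma$, we can join any $x,y\in V(\Gamma)$ by a path of length $\ell$ with any prescribed orientations of its arcs. Its interior vertices are new and lie in $V_1\cup V_2$. If $x=y$, we obtain a cycle.

*Proof.* Using Lemma 4, grow trees of depth $g$ from $x$ and from $y$ into $V_1$. Each root has one child, and every other non-leaf has two children. Orient the levels according to the first and last $g$ arcs of the required path. The non-root vertices are new and distinct, and fewer than $s$ requests are in use.

Each tree has at least $cn/200$ leaves. By (P2) and Lemma 3(a), each leaf set has at least $cn/2$ neighbours in $V_2$ in each direction.

Let $X_j$ be the set of vertices reachable from a leaf of the first tree by a correctly oriented path of $j$ further arcs, with all vertices after the leaf in $V_2\setminus V(\Gamma)$. Then $|X_1|\ge cn/4$.

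Put $\beta=c/4$. Let $j<t$ and $X\subseteq X_j$ with $|X|\ge cn/4$, and fix one such path to each vertex of $X$. A neighbour in $V_2$, in the required direction, extends the path unless it lies on that path or in $\Gamma$. So the number of arcs in the required direction between $X$ and $V_2\setminus X_{j+1}$ is at most
$$t|X|+dn^{0.6}\le\beta\nu_1d|X|/2.$$
By (P3), $D[V_2]$ is a $(\nu_1,d)$-network. Lemma 3(b) therefore gives
$$|X_{j+1}|\ge(1+\beta\nu_1/2)\min\big(|X_j|,\ \lfloor(1-\beta)|V_2|\rfloor\big).$$
By the choice of $t$, we get $|V_2\setminus X_t|<cn/2$. So some vertex of $X_t$ is joined, in the required direction, to a leaf of the second tree. This completes the path. Finally, restrict the assignment by dropping the new requests not used on this path. $\square$

### Switches

Put $k=\ell/2$, which is even. A *switch* consists of:

- an alternating cycle on vertices $a_1,b_1,\dots,a_k,b_k$, with arcs $a_jb_j$ and $a_jb_{j-1}$ (indices modulo $k$);
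- directed paths from $b_j$ to $a_{j+2}$, for $1\le j\le k-2$, with new and disjoint interiors.

Using the arcs $a_jb_j$, the switch is covered by two disjoint directed paths. Its *first lane* runs from $a_1$ to $b_{k-1}$, and its *second lane* runs from $a_2$ to $b_k$.

Using the arcs $a_jb_{j-1}$ instead, the same vertices are covered by the arc $a_1b_k$ and the path
$$a_2b_1\leadsto a_3b_2\leadsto\cdots\leadsto a_kb_{k-1}.$$
So if the two lanes lie on different cycles of a cycle factor, *flipping* to the second cover merges those two cycles.

Use the Claim to build $m-1$ disjoint switches, one from each initial vertex of $\Gamma$ in $V_2$. Then, for each $i\le m$, use it to link the following by directed paths, in order:

1. the last vertex of $P_i$;
2. the second lane of switch $i-1$, if $i>1$;
3. the first lane of switch $i$, if $i<m$;
4. the first vertex of $P_i$.

All total degrees in $\Gamma$ stay at most three, and we use $O(m\ell^2)\le n^{0.6}$ vertices.

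Each $P_i$ is now completed to a directed cycle by a directed path $L_i$ in $V_1\cup V_2$. The paths $L_i$ are disjoint and together cover all the switches. Let $R=\bigcup_iV(L_i)$.

### Completing the cycle

Let $W=(V_1\cup V_2\cup V_3)\setminus R$. Since $W\supseteq V_3$, (P3) shows that $D[W]$ is a $(\nu_1,d)$-network. By Corollary 6(a), it has a cycle factor with at most $n^{0.3}$ cycles.

Form $D'$ from $D$ by contracting each $L_i$ to a vertex $h_i$. This vertex takes the in-arcs of the first vertex of $L_i$ and the out-arcs of the last. Precisely, $D'$ has adjacency matrix $A[S,T]$. Here $S$ consists of $V\setminus R$ and the last vertices of the $L_i$, and $T$ consists of $V\setminus R$ and their first vertices. By (P3) with $U=V$ and $i=0$, the digraph $D'$ is a $(\nu_0,d)$-network on $n'\ge n-n^{0.6}$ vertices.

The cycles $h_iP_i$ and the cycles covering $W$ form a cycle factor of $D'$. At most $n^{0.3}$ of its cycles avoid $H=\{h_1,\dots,h_m\}$. At most $|W|\le6qn$ vertices lie on cycles longer than $\sqrt{n'}$. Corollary 6(b), with $\delta=13q$, gives a cycle factor of $D'$ in which every cycle meets $H$.

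Undo the contractions. We obtain a cycle factor of $D$ that contains every $L_i$, and in which every cycle contains some $L_i$.

For $i=1,\dots,m-1$ in turn, flip switch $i$ if its lanes currently lie on different cycles. Cycles only merge, and after step $i$ the sets $V(L_i)$ and $V(L_{i+1})$ lie on one cycle. The final cycle factor is therefore a Hamilton cycle. $\square$

## 6. Proof of Theorem 2

Take $1/C\ll\eta\ll\varepsilon$.

**(a)** We prove the statement for $(p,2\eta)$-sparse digraphs on $n\ge1/\eta$ vertices. Let $|X|+|Y|=n$, and by symmetry assume $|X|\le n/2$. Since $|V\setminus Y|=|X|$,
$$e(X,Y)\ge(\tfrac12+\varepsilon)pn|X|-p|X|^2-4\eta pn|X|\ge\tfrac\varepsilon2pn|X|.\tag{9}$$
So Theorem 1 applies with $\nu=\varepsilon/2$.

**(b)** We first show that $\mathcal D(n,p)$ is a.a.s. $(p,\eta)$-sparse. A binomial variable of mean $\mu$ exceeds $\mu+t$ with probability at most $(1+t/\mu)^{-t/2}$.

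Let $\max(|X|,|Y|)=x\ge1$, and take $t=\eta pnx$. Since $\mu\le px^2$, the pair $(X,Y)$ violates sparseness with probability at most
$$(1+\eta n/x)^{-\eta Cx/2}\le(1+n/x)^{-\eta^2Cx/2}\le(1+n/x)^{-5x}.$$
There are at most $(en/x)^{2x}\le(1+n/x)^{4x}$ such pairs, and $\sum_{x=1}^n(1+n/x)^{-x}=o(1)$.

Now let $H$ be a subdigraph on $n'\ge1$ vertices with $\delta^0(H)\ge(1/2+\varepsilon)pn$. Sparseness gives
$$(\tfrac12+\varepsilon)pnn'\le pn'^2+2\eta pnn',$$
so $n'\ge n/2$. Hence $H$ is $(p,2\eta)$-sparse, and the proof of (a) applies.

**(c)** In an $(n,d,\lambda)$-digraph,
$$e(X,Y)\le\tfrac dn|X||Y|+\lambda\sqrt{|X||Y|}.\tag{10}$$
So every spanning subdigraph is $(d/n,1/C)$-sparse. Some entry of $A-\frac dnJ$ has absolute value at least $1/2$, so $\lambda\ge1/2$ and $n>d\ge C/2$. The proof of (a) applies.

**(d)** As in (c), it suffices to verify (1) with $p=d/n$ and $\nu=\varepsilon/100$. Put $\kappa=3/8+\varepsilon$ and $\omega=3\nu$.

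Let $|X|+|Y|=n$. If $\min(|X|,|Y|)\le n/4$, the computation in (9) gives (1). Otherwise, suppose for a contradiction that $e(X,Y)<\nu dn$. Write
$$|X\cap Y|=|V\setminus(X\cup Y)|=an,\qquad|X\setminus Y|=bn,\qquad|Y\setminus X|=b'n,$$
so that $2a+b+b'=1$. We count arcs using (10) in the host graph, noting that each edge gives at most one arc.

Counting out-arcs of $X$ gives $\kappa(a+b)\le(a+b)^2+\omega$. Hence $a+b\ge\kappa-4\omega>3/8$. Similarly, $a+b'>3/8$.

Every arc inside $X\cap Y$ goes from $X$ to $Y$. So counting both in- and out-arcs of $X\cap Y$ gives $2\kappa a\le a(1-a)+\omega$. This forces $a<1/4$, and therefore $b,b'>1/8$.

An out-arc of $X\setminus Y$ ends in $Y$, in $X\setminus Y$, or outside $X\cup Y$. Hence $\kappa b\le b^2/2+ab+\omega$, which gives $\kappa\le b/2+a+8\omega$. Counting in-arcs of $Y\setminus X$ gives the same inequality with $b'$ in place of $b$. Adding the two,
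$$\tfrac34+2\varepsilon\le\tfrac12+a+16\omega<\tfrac34+\varepsilon,$$
a contradiction. $\square$

## References

1. D. Bradač and O. Janzer, *Hamiltonicity of regular sublinear expanders*, arXiv:2605.15043.
2. G. Brito, I. Dumitriu and K. D. Harris, *Spectral gap in random bipartite biregular graphs and applications*, Combin. Probab. Comput. 31 (2022).
3. P. Condon, A. Espuny Díaz, A. Girão, D. Kühn and D. Osthus, *Dirac's theorem for random regular graphs*, Combin. Probab. Comput. 30 (2021).
4. C. Cooper, A. Frieze and M. Molloy, *Hamilton cycles in random regular digraphs*, Combin. Probab. Comput. 3 (1994).
5. N. Draganić, J. Kim, H. Lee, D. Munhá Correia, M. Pavez-Signé and B. Sudakov, *Hamilton cycles in pseudorandom graphs: resilience and approximate decompositions*, arXiv:2507.22807.
6. N. Draganić, R. Montgomery, D. Munhá Correia, A. Pokrovskiy and B. Sudakov, *Hamiltonicity of expanders: optimal bounds and applications*, arXiv:2402.06603.
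7. P. Feldman, J. Friedman and N. Pippenger, *Wide-sense nonblocking networks*, SIAM J. Discrete Math. 1 (1988).
8. A. Ferber, G. Kronenberg and E. Long, *Packing, counting and covering Hamilton cycles in random directed graphs*, Israel J. Math. 220 (2017).
9. A. Ferber, R. Nenadov, A. Noever, U. Peter and N. Škorić, *Robust Hamiltonicity of random directed graphs*, J. Combin. Theory Ser. B 126 (2017).
10. R. Häggkvist, *Hamilton cycles in oriented graphs*, Combin. Probab. Comput. 2 (1993).
11. D. Hefetz, A. Steger and B. Sudakov, *Random directed graphs are robustly Hamiltonian*, Random Structures Algorithms 49 (2016); arXiv:1404.4734.
12. J. Hyde, N. Morrison, A. Müyesser and M. Pavez-Signé, *Spanning trees in pseudorandom graphs via sorting networks*, Proc. Amer. Math. Soc. (2025).
13. L. Kelly, D. Kühn and D. Osthus, *A Dirac-type result on Hamilton cycles in oriented graphs*, Combin. Probab. Comput. 17 (2008).
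14. D. Kleitman and K. Winston, *On the number of graphs without 4-cycles*, Discrete Math. 41 (1982).
15. D. Kühn, D. Osthus and A. Treglown, *Hamiltonian degree sequences in digraphs*, J. Combin. Theory Ser. B 100 (2010).
16. R. Kyng, K. Luh and Z. Song, *Four deviations suffice for rank 1 matrices*, Adv. Math. 375 (2020); arXiv:1901.06731.
17. A. Lo and V. Patel, *Hamilton cycles in sparse robustly expanding digraphs*, Electron. J. Combin. 25 (2018), P3.44.
18. R. Montgomery, *Hamiltonicity in random directed graphs is born resilient*, Combin. Probab. Comput. 29 (2020); arXiv:1901.09605.
19. A. Müyesser, *Hamiltonicity of mildly pseudorandom regular graphs*, arXiv:2609.35766.
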